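\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{On the Erd\H{o}s matching conjecture up to one edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured in 1965 that, for $n\ge km$, every $k$-uniform hypergraph with $n$ vertices and more than $\max\{\binom nk-\binom{n-m+1}{k},\binom{km-1}{k}\}$ edges contains $m$ pairwise disjoint edges. Recent work confirms this when $k+m\ge 2^{45}$. We prove that, for every $k\ge2$, every $m$ and every $n\ge (k+1)m-1$, the conjecture holds up to one edge: $\binom nk-\binom{n-m+1}{k}$ edges always force $m-1$ pairwise disjoint ones. No parameter is assumed to be large. We build the matching one edge at a time. The key lemma finds an edge and a vertex whose removal hardly changes the density of non-edges. Its proof uses a betting strategy on a random edge and the FKG inequality, and needs no stability analysis, rounding of fractional matchings or computer search.
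\end{abstract}

{\bf Key words:} Erd\H{o}s matching conjecture, Stable hypergraphs, Martingales, FKG inequality

\section{Introduction}

We write $[n]=\{1,\dots,n\}$, and $\binom Vk$ stands for the collection of $k$-element subsets of $V$. A \emph{$k$-graph} on $V$ is a subset $F\subseteq\binom Vk$, whose members are its \emph{edges}. For $T\subseteq V$, the $k$-graph $F-T$ on $V\setminus T$ consists of the edges that avoid $T$. A collection of pairwise disjoint edges is a \emph{matching}, and $\nu(F)$ is the number of edges in a largest one.

For $n\ge km$ there are two obvious $k$-graphs on $[n]$ with $\nu<m$. One is $S(n,m,k)$, which consists of all $k$-sets meeting $[m-1]$, and the other is $D(n,m,k)=\binom{[km-1]}{k}$. The larger of them has
\[
f(n,m,k):=\max\left\{\binom nk-\binom{n-m+1}{k},\ \binom{km-1}{k}\right\}
\]
edges. The \emph{Erd\H{o}s matching conjecture} says that nothing does better.

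\begin{conj}[\cite{Erdos65}]\label{EMC}
Let $n,k,m$ be positive integers with $n\ge km$. If $F$ is a $k$-graph on $[n]$ with $|F|>f(n,m,k)$, then $\nu(F)\ge m$.
\end{conj}

The cases $m=2$ and $k=2$ are the theorems of Erd\H{o}s, Ko and Rado \cite{EKR} and of Erd\H{o}s and Gallai \cite{EG}. The case $k=3$ is due to {\L}uczak and Mieczkowska \cite{LM14} for large $n$ and to Frankl \cite{F17} in general. A rainbow version, with $m$ different $k$-graphs, was proposed in \cite{AH,HLS12}. Gao, Lu, Ma and Yu \cite{GLMY} proved it for $k=3$ and large $n$, and their paper was the starting point of this work.

For arbitrary $k$ and $m$, Frankl improved earlier bounds from \cite{Erdos65,BDE76,HLS12} to the following.

\begin{thm}[\cite{Fr13}]\label{frankl}
Conjecture~\ref{EMC} holds when $n\ge(2m-1)k-m+1$.
\end{thm}

Much more is known when some parameter is large. For large $m$, Frankl and Kupavskii \cite{FK22} lowered the bound on $n$ to about $5km/3$. The case $k=4$ was treated by Frankl, Lu, Ma and Wu \cite{FLMW} in a range of large $n$, and by Hou, Hu and Liu \cite{HHL} for $m\ge6005$. Following the proofs of Feige's conjecture \cite{FHW,NW} and Samuels' conjecture \cite{LingS}, Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+1)(m-1)$ for fixed $k$ and large $m$. Chi, Sun and Wang \cite{CSW} then covered all $n$ in that setting; see \cite{CLSW} for the rainbow version. The threshold on $m$ was made independent of $k$ in \cite{WL}. Finally, Iarovikova, Koshelev, Kupavskii, Noskov, Shubin, Sokolov, Terekhov and Tian \cite{IKK} and, independently, Ling \cite{Ling} proved the conjecture for all but finitely many triples $(n,m,k)$. Ling's result also covers the rainbow version. For Conjecture~\ref{EMC} it gives the explicit condition $k+m\ge2^{45}$, with computer assistance.

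For general $k$ and $m$ below these thresholds, the best result we know is still Theorem~\ref{frankl}. When $n$ is near $km$, it supplies only about half of the predicted matching. Our main result supplies all of it except one edge, for every $k$ and $m$.

\begin{thm}\label{main}
Let $k\ge2$, $m\ge1$ and $n\ge(k+1)m-1$ be integers. If $F$ is a $k$-graph on $[n]$ with
\[
|F|\ge\binom nk-\binom{n-m+1}{k},
\]
then $\nu(F)\ge m-1$.
\end{thm}

The conclusion is attained by $S(n,m,k)$. Thus $S(n,m,k)$ has the least matching number among all $k$-graphs of its size on $[n]$. Conjecture~\ref{EMC} predicts that one more edge raises this minimum to $m$. We also obtain statements for smaller $n$ and for the number of edges.

\begin{cor}\label{cor}
Let $k,m\ge2$ and $n\ge km$, and let $F$ be a $k$-graph on $[n]$.
\begin{itemize}
\item[(i)] If $|F|>f(n,m,k)$, then $\nu(F)\ge\min\{m,\lfloor\frac{n+1}{k+1}\rfloor\}-1$. In particular, if $k\ge m-2$, then $\nu(F)\ge m-2$ for every $n\ge km$.
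\item[(ii)] If $\nu(F)<m$ and $n\ge(k+1)m+k$, then $|F|<\frac{m}{m-1}f(n,m,k)$.
\end{itemize}
\end{cor}

We do not prove Conjecture~\ref{EMC} itself. The last edge is missing, the loss may be larger when $km\le n<(k+1)m-1$, and we do not treat the rainbow version. Theorem~\ref{main} is new in the range left open by \cite{IKK,Ling}, and its proof uses none of the recent results above.

We now describe the proof. Take $n=(k+1)m-1$, so that the density of non-edges is at most roughly $(k/(k+1))^k$. We remove $k+1$ vertices containing an edge, and repeat. To choose them, we construct a nonnegative weighting of the $(k+1)$-sets that contain an edge. A removal chosen by this weighting multiplies the density of non-edges by about $1+1/(2m^2)$. This is just small enough for the process to run until $3k+2$ vertices remain, and the Erd\H{o}s--Ko--Rado theorem then gives two more edges.

Some features of the argument have predecessors. The link between matchings and tail probabilities is due to Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov \cite{AFH12}, and $(k/(k+1))^k$ is the sharp constant in Feige's inequality \cite{FHW,NW}. We truncate one random variable at a time, which is similar in spirit to the cap moves of Han and Nie \cite{HN} and to a step in \cite{CSW}. Induction on the size of the matching is also used for small $m$ in \cite{IKK,Ling}. Here the truncation is applied to the hypergraph directly, with no fractional cover.

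Section~2 collects the tools we need. The betting strategy is defined in Section~3 and turned into a weighting in Section~4. In Section~5 we estimate the total weight, and in Section~6 we deduce the deletion lemma. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~7.

\section{Previous results and lemmas}

All vertex sets are sets of integers. For $k$-sets $A=\{a_1<\dots<a_k\}$ and $B=\{b_1<\dots<b_k\}$, the relation $A\le B$ means that $a_i\le b_i$ for every $i$. Equivalently, $B$ arises from $A$ by repeatedly replacing one vertex with a larger one. We call $F$ {\bf stable} if $A\le B$ and $B\in F$ imply $A\in F$. If $F$ is stable, then so is $F-T$. For a $k$-graph $F$ on $V$, put
\[
q(F):=1-|F|\Big/\binom{|V|}{k},
\]
the density of its non-edges.

\begin{lem}[see \cite{F87}]\label{shift}
For every $k$-graph $F$ on $[n]$ there is a stable $k$-graph $F'$ on $[n]$ with $|F'|=|F|$ and $\nu(F')\le\nu(F)$.
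\end{lem}

\begin{thm}[\cite{EKR}]\label{ekr}
If $n\ge2k$ and $F$ is a $k$-graph on $[n]$ with $\nu(F)\le1$, then $q(F)\ge1-k/n$.
\end{thm}

The next lemma is a standard way to reduce the number of vertices.

\begin{lem}\label{restrict}
Let $n-m\ge k$, and let $F$ be a stable $k$-graph on $[n]$ with at most $\binom{n-m+1}{k}$ non-edges. Then $F-\{n\}$ has at most $\binom{n-m}{k}$ non-edges.
\end{lem}

\begin{proof}
Suppose that $F-\{n\}$ has more than $\binom{n-m}{k}$ non-edges. By the Kruskal--Katona theorem \cite{Kat,Kru}, at least $\binom{n-m}{k-1}$ sets of size $k-1$ are contained in one of them. Adding $n$ to such a set gives a non-edge of $F$, as $F$ is stable. So $F$ has more than $\binom{n-m}{k}+\binom{n-m}{k-1}=\binom{n-m+1}{k}$ non-edges, a contradiction.
\end{proof}

We write $\avg_V$, $\Var_V$ and $\Cov_V$ for the mean, variance and covariance under the uniform distribution on $V$. Recall that
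\begin{equation}\label{cov}
\Cov_V(g,g')=\frac1{|V|^2}\sum_{u>v}\big(g(u)-g(v)\big)\big(g'(u)-g'(v)\big).
\end{equation}
In particular, two nondecreasing functions have nonnegative covariance. We also use that $\Var_Ug\le\frac{|V|}{|U|}\Var_Vg$ for nonempty $U\subseteq V$.

Let $|V|>k$ and $\omega:V\to(0,\infty)$. An {\bf $\omega$-random} set is a member $B$ of $\binom Vk$ chosen with probability proportional to $\prod_{v\in B}\omega(v)$. The order $\le$ makes $\binom Vk$ a distributive lattice, whose meet and join are the coordinatewise minimum and maximum. The weights of $A$ and $B$ have the same product as the weights of their meet and join. So the FKG inequality gives the following.

\begin{thm}[\cite{FKG}]\label{fkg}
Let $B$ be an $\omega$-random set. If $g$ is nondecreasing and $\delta$ is nonincreasing on $(\binom Vk,\le)$, then $\E[g(B)\delta(B)]\le\E g(B)\cdot\E\delta(B)$.
\end{thm}

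We also need an estimate for the inclusion probabilities of such a set.

\begin{lem}\label{inclusion}
Let $k\ge2$, $n\ge4k$ and $n-k<|V|\le n$. Let $\omega:V\to[1,2]$ satisfy $\sum_{v\in V}\omega(v)\le n$, and let $\pi(v)$ be the probability that an $\omega$-random set contains $v$. If $\omega(u)\ge\omega(v)$, then
\[
\pi(u)-\pi(v)\ge\frac{k(|V|-k)}{(n+k)^2}\big(\omega(u)-\omega(v)\big).
\]
\end{lem}

\begin{proof}
Put $r=|V|-k$, and let $\Sigma_i(U)$ be the $i$-th elementary symmetric polynomial in the numbers $\omega(x)$, $x\in U$. For $u\ne v$ we have
\[
\pi(u)-\pi(v)=\big(\omega(u)-\omega(v)\big)\frac{\Sigma_{k-1}(V\setminus\{u,v\})}{\Sigma_k(V)}.
\]
Every $(k-1)$-set leaves weight at most $n-k+1$ outside it, so $k\Sigma_k(V)\le(n-k+1)\Sigma_{k-1}(V)$. In the same way, $(k-1)\Sigma_{k-1}(U)\ge r\Sigma_{k-2}(U)$ whenever $|U|\ge|V|-2$. Hence adding one vertex to such a set $U$ multiplies $\Sigma_{k-1}(U)$ by at most $1+(2k-2)/r$. It follows that
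\[
\frac{\Sigma_{k-1}(V\setminus\{u,v\})}{\Sigma_k(V)}\ge\frac{kr}{n-k+1}\cdot\frac{r}{(r+2k-2)^2}.
\]
The last fraction is decreasing for $r\ge2k-2$, and $2k<r\le n-k$. So the right side is at least
\[
kr\cdot\frac{n-k}{(n-k+1)(n+k-2)^2}\ge\frac{kr}{(n+k)^2},
\]
where the inequality holds since $1+\frac1{n-k}\le1+\frac4{n+k}\le\big(\frac{n+k}{n+k-2}\big)^2$.
\end{proof}

\section{A betting strategy}

Throughout Sections 3--5 we fix integers $k\ge2$ and $m\ge4$, and put
\[
n=(k+1)m-1,\qquad \theta=\frac k{k+1},\qquad p=\frac kn\le\frac1m,\qquad \rho=\frac k{n-k}=\frac\theta{m-1}.
\]
We also fix a stable $k$-graph $F$ on $[n]$ with $0<q<1$, where $q=q(F)$. Let $G=\binom{[n]}k\setminus F$. Its indicator $\one_G$ is nondecreasing. Put
\[
N=k(q^{-1/k}-1)\ge\log(1/q)>0.
\]

Let $(X_1,\dots,X_k)$ be a uniformly random sequence of distinct vertices, and let $X=\{X_1,\dots,X_k\}$. The \emph{history} at step $t\in[k]$ is $(X_1,\dots,X_{t-1})$. Put
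\[
V_t=[n]\setminus\{X_1,\dots,X_{t-1}\},\qquad n_t=|V_t|=n-t+1,\qquad r_t=n_t-k.
\]
Consider the martingale $M_t=\mathbb P(X\in G\mid X_1,\dots,X_t)$, which runs from $M_0=q$ to $M_k=\one_G(X)$. Given the history at step $t$, define $a_t:V_t\to[-1,\infty)$ by
\[
M_t=M_{t-1}\big(1+a_t(X_t)\big),
\]
with $a_t\equiv0$ if $M_{t-1}=0$. Then $\avg_{V_t}a_t=0$. Moreover $a_t$ is nondecreasing. Indeed, for $v<u$ in $V_t$, exchanging $v$ and $u$ maps the completions of the history in $G$ that contain $v$ injectively to those that contain $u$.

We start with capital $W_0=N$. At step $t$ we choose a nondecreasing function $h_t:V_t\to[-1,W_{t-1}]$, depending only on the history, and set
\[
W_t=W_{t-1}-h_t(X_t)\ge0.
\]
The aim is to spend all the capital whenever $X\in G$. We keep $\avg_{V_t}h_t\le0$, and define $h_t$ as follows.

Let $\chi_s=1$ if $W_0,\dots,W_{s-1}$ are all at most $m-2$, and $\chi_s=0$ otherwise. For $v\in V_t$, put
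\[
\omega_t(v)=1+\sum_{s<t}\chi_s\frac{1+h_s(v)}{n_s}.
\]
This function is nondecreasing. It satisfies $1\le\omega_t\le1+\frac{(k-1)(m-1)}{n-k}\le2$, and its sum over $V_t$ is at most $n_t+(t-1)=n$. Let $\pi_t$ be the inclusion probabilities of an $\omega_t$-random $k$-subset of $V_t$. By Lemma~\ref{inclusion}, $\pi_t$ is nondecreasing. Now put
\[
h_t=\min\{a_t+\alpha_t,\ W_{t-1}\},\qquad d_t=a_t-h_t=\max\{-\alpha_t,\ a_t-W_{t-1}\},
\]
where $\alpha_t\ge0$ is the least number for which
\begin{equation}\label{balance}
\sum_{v\in V_t}\big(1-\pi_t(v)\big)d_t(v)=0.
\end{equation}

Such a number exists by continuity. For $\alpha_t=0$ we have $d_t\ge0$. For large $\alpha_t$ we have $d_t=a_t-W_{t-1}$, and then the sum in \eqref{balance} is at most $0$, because $1-\pi_t$ is nonincreasing and $a_t$ is nondecreasing with mean zero.

Both $h_t$ and $d_t$ are nondecreasing, and $-1\le h_t\le W_{t-1}$. Since $\avg_{V_t}\pi_t=k/n_t$, equation \eqref{balance} gives
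\begin{equation}\label{sigma}
\sigma_t:=-\avg_{V_t}h_t=\avg_{V_t}d_t=\frac{n_t}{r_t}\Cov_{V_t}(\pi_t,d_t)\ge0.
\end{equation}
So $h_t$ has all the required properties.

\begin{lem}\label{capital}
For every $t$ we have $M_te^{W_t}\le qe^N$. If $X\in G$, then $W_k=0$, that is, $\sum_{t=1}^kh_t(X_t)=N$.
\end{lem}

\begin{proof}
Write $a=a_t(X_t)$. At each step, either $W_t=0$ or $W_t\le W_{t-1}-a$. In the first case $M_te^{W_t}\le1\le qe^N$. In the second case $M_te^{W_t}\le M_{t-1}e^{W_{t-1}}$, since $1+a\le e^a$. This proves the first statement.

Suppose that $X\in G$, so that every $M_t$ is positive. We show by induction that
\[
W_t\le(k-t)\big(M_t^{-1/(k-t)}-1\big)\qquad\text{for }0\le t<k.
\]
This is an equality for $t=0$, and it is clear if $W_t=0$. Otherwise, with $j=k-t$, we have
\[
W_t\le(j+1)M_{t-1}^{-1/(j+1)}-(1+a)-j\le jM_t^{-1/j}-j,
\]
where the second inequality is the AM--GM inequality for $1+a$ and $j$ copies of $M_t^{-1/j}$. In particular $W_{k-1}\le1/M_{k-1}-1=a_k(X_k)$. Hence $h_k(X_k)=W_{k-1}$ and $W_k=0$.
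\end{proof}

Next we run the same strategy on a sequence that must avoid a $k$-set $B$. The functions $M_t$ and $h_t$ of the sequence are not changed. For a $k$-set $B\subseteq V_t$, define
\[
y_t(B)=\avg_{V_t\setminus B}(1+h_t),\qquad Z_t(B)=\prod_{s\le t}\frac1{y_s(B)},\qquad Z_0=1.
\]
If $M_t>0$ and $B$ avoids $X_1,\dots,X_t$, then $1+h_s(X_s)>0$ for all $s\le t$, so $Z_t(B)$ is finite. When $M_t=0$, we read $M_tZ_t(B)$ as $0$.

\begin{lem}\label{super}
Given $(X_1,\dots,X_k)$, let $B$ be a uniformly random $k$-subset of $[n]\setminus X$. Then $\E[\one_G(X)\one_G(B)Z_k(B)]\le q^2$.
\end{lem}

\begin{proof}
We show that $\E[M_t\one_G(B)Z_t(B)]$ does not increase with $t$. This is enough, as it equals $q^2$ for $t=0$.

Fix a history at step $t$ with $M_{t-1}>0$. Given this history, $B$ is uniform in $\binom{V_t}{k}$. Given $B$ as well, $X_t$ is uniform in $V_t\setminus B$, so $M_t$ has conditional mean
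\[
M_{t-1}\big(y_t(B)+\delta(B)\big),\qquad\text{where }\delta(B)=\avg_{V_t\setminus B}d_t.
\]
If $\alpha_t=0$, then $d_t\equiv0$ by \eqref{balance}, and there is nothing more to prove. So assume $\alpha_t>0$. Then $y_t(B)>0$ for every $B$, and it remains to show that
\begin{equation}\label{need}
\sum_{B\in\binom{V_t}k}\one_G(B)Z_t(B)\delta(B)\le0.
\end{equation}

Let $B'$ arise from $B$ by replacing $v\in B$ with a larger vertex $u\in V_t\setminus B$. For $s\le t$ we have $r_sy_s(B')\le\sum_{x\in V_s}(1+h_s(x))\le n_s$, and therefore
\[
\frac{y_s(B)}{y_s(B')}=1+\frac{h_s(u)-h_s(v)}{r_sy_s(B')}\ge1+\frac{h_s(u)-h_s(v)}{n_s}.
\]
Multiplying these inequalities and using $\omega_t(v)\ge1$, we get
\[
\frac{Z_t(B')}{Z_t(B)}\ge1+\omega_t(u)-\omega_t(v)\ge\frac{\omega_t(u)}{\omega_t(v)}.
\]
Thus $\one_G(B)Z_t(B)/\prod_{x\in B}\omega_t(x)$ is a nondecreasing function of $B$. The function $\delta$ is nonincreasing, and by \eqref{balance} it has mean zero on an $\omega_t$-random set. Now Theorem~\ref{fkg} gives \eqref{need}.
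\end{proof}

\section{A weighting of the $(k+1)$-sets}

For a sequence $(X_1,\dots,X_k,Y)$ of distinct vertices, consider the number
\begin{equation}\label{weight}
\one_G(X)\sum_{t=1}^k\frac{n-2k}{r_t}\big(h_t(X_t)-h_t(Y)\big).
\end{equation}
For a $(k+1)$-set $T$, let $w(T)$ be the average of \eqref{weight} over all orderings of $T$.

\begin{lem}\label{positive}
We have $w(T)\ge0$ for every $T$, and $w(T)=0$ if $T$ contains no edge of $F$.
\end{lem}

\begin{proof}
Fix $t$, and pair each ordering with the one obtained by exchanging $X_t$ and $Y$. The two orderings have the same function $h_t$. Their $t$-th terms add up to a positive multiple of
\[
\big(\one_G(T\setminus\{Y\})-\one_G(T\setminus\{X_t\})\big)\big(h_t(X_t)-h_t(Y)\big).
\]
This is nonnegative, because $\one_G$ and $h_t$ are nondecreasing. It vanishes if both $k$-sets lie in $G$.
\end{proof}

To compute averages of $w$, put
\[
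P_t=\frac1q\E\big[\one_G(X)\big(h_t(X_t)-\avg_{V_t}h_t\big)\big],\qquad \ell_t=\rho\,\frac{k-t+1}{n-k-t+1}.
\]

\begin{lem}\label{averages}
Let $T$ be a uniformly random $(k+1)$-subset of $[n]$. Then
\[
\E w(T)=q\sum_{t=1}^k(1-\ell_t)P_t\qquad\text{and}\qquad
\E\big[w(T)\,q(F-T)\big]\le q^2\Big(\frac{N+k}{k+1}\Big)^{k+1}.
\]
\end{lem}

\begin{proof}
Let $U\subseteq[n]$ with $|U|>k$, and let $(X_1,\dots,X_k,Y)$ be a uniformly random sequence of distinct vertices of $U$. Put $U_t=U\cap V_t$. Given $X_1,\dots,X_k$, the conditional mean of $h_t(Y)$ is
\[
\frac1{|U|-k}\Big(|U_t|\avg_{U_t}h_t-\sum_{i=t}^kh_t(X_i)\Big).
\]
Given the history at step $t$, the vertices $X_t,\dots,X_k$ are exchangeable, and $\one_G(X)$ is symmetric in them. Hence
\begin{equation}\label{exchange}
\E\big[\one_G(X)\big(h_t(X_t)-h_t(Y)\big)\big]=\frac{|U_t|}{|U|-k}\,\E\big[\one_G(X)\big(h_t(X_t)-\avg_{U_t}h_t\big)\big].
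\end{equation}
Taking $U=[n]$ gives the first statement, since $\frac{(n-2k)n_t}{r_t(n-k)}=1-\ell_t$.

For the second, let $B$ be a uniformly random $k$-subset of $[n]\setminus T$. Then $q(F-T)$ is the conditional mean of $\one_G(B)$ given $T$. Condition instead on $B$, and apply \eqref{exchange} with $U=[n]\setminus B$. The factor $|U_t|/(|U|-k)=r_t/(n-2k)$ cancels the coefficient in \eqref{weight}. By Lemma~\ref{capital},
\[
\E\big[w(T)\,q(F-T)\big]=\E\Big[\one_G(X)\one_G(B)\Big(N+k-\sum_{t=1}^ky_t(B)\Big)\Big].
\]
For $X\in G$ we have
\[
N+k-\sum_{t=1}^ky_t(B)\le\Big(\frac{N+k}{k+1}\Big)^{k+1}Z_k(B).
\]
This is trivial if the left side is negative. Otherwise it is the AM--GM inequality for the left side and $y_1(B),\dots,y_k(B)$. Lemma~\ref{super} completes the proof.
\end{proof}

\section{The total weight}

In this section we bound $\E w(T)$ from below. The numbers $\ell_t$ decrease from $\ell_1=\rho^2$ to nearly $0$, so the loss is greatest when the sum $\sum P_t$ is concentrated on early steps. We show that any such concentration is almost fully repaid by the terms $\sigma_t$. The loss is then close to the middle value
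\[
\bar\ell:=\rho\,\frac{k+1}{2n-3k+1}\le\frac{\rho}{2m-3}.
\]

\begin{lem}\label{mass}
We have $\E w(T)\ge q(1-\rho^2)N$. If $m\ge6$, then also
\[
\E w(T)\ge q\Big((1-\bar\ell-8p^4)N-\frac{\rho^2}2(m-2)e^{N-m+2}\Big).
\]
\end{lem}

\begin{proof}
For functions $g,g'$ on $V_t$ that are determined by the history at step $t$, put
\[
\langle g,g'\rangle_t=\frac1q\E\big[M_{t-1}\Cov_{V_t}(g,g')\big].
\]
This is a positive semidefinite bilinear form, and by the definition of $a_t$,
\begin{equation}\label{form}
\langle g,a_t\rangle_t=\frac1q\E\big[\one_G(X)\big(g(X_t)-\avg_{V_t}g\big)\big].
\end{equation}
So $P_t=\langle h_t,a_t\rangle_t\ge0$. By Lemma~\ref{capital} and \eqref{sigma},
\[
P:=\sum_{t=1}^kP_t=N+\sigma,\qquad\text{where }\sigma:=\frac1q\sum_{t=1}^k\E[M_{t-1}\sigma_t]\ge0.
\]
Since $\ell_t\le\rho^2$, the first bound follows from Lemma~\ref{averages}.

From now on let $m\ge6$. For $t<i$, define
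\[
Q_t=\langle\chi_th_t,a_t\rangle_t,\qquad R_{ti}=\frac{n_i}{n_t}\langle\chi_th_t,d_i\rangle_i,\qquad R=\sum_{t<i}R_{ti}.
\]
All the functions involved are nondecreasing, so $0\le Q_t\le P_t$ and $R_{ti}\ge0$.

\begin{claim}\label{c1}
$\sum_t(P_t-Q_t)\le(m-2)e^{N-m+2}+\sigma$.
\end{claim}

\noindent{\it Proof.} Let $\tau$ be the first time at which $W_\tau>m-2$, and let $\tau=\infty$ if there is none. Then $\chi_t=0$ exactly when $t>\tau$. If $X\in G$ and $\tau<\infty$, then $\sum_{t>\tau}h_t(X_t)=W_\tau$. Hence \eqref{form} gives
\[
\sum_t(P_t-Q_t)\le\frac1q\E\big[M_\tau W_\tau\one_{\{\tau<\infty\}}\big]+\sigma.
\]
By Lemma~\ref{capital}, $M_\tau W_\tau\le qe^NW_\tau e^{-W_\tau}$. The claim follows, since $xe^{-x}$ is decreasing for $x\ge1$. \qed

\begin{claim}\label{c2}
$\sigma\ge\dfrac{k}{(n+k)^2}\,R$.
\end{claim}

\noindent{\it Proof.} By \eqref{sigma}, \eqref{cov} and Lemma~\ref{inclusion},
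\[
\sigma_i\ge\frac{kn_i}{(n+k)^2}\Cov_{V_i}(\omega_i,d_i)=\frac{k}{(n+k)^2}\sum_{t<i}\frac{n_i}{n_t}\Cov_{V_i}(\chi_th_t,d_i).
\]
Multiply by $M_{i-1}/q$, take expectations and sum over $i$. \qed

\begin{claim}\label{c3}
For $t<i$ and $c\ge0$, we have $Q_t-P_i\le2cR_{ti}+(1-c)^2Q_t$.
\end{claim}

\noindent{\it Proof.} Let $g=\chi_t(h_t-\avg_{V_t}h_t)$. Then $\avg_{V_i}g=-\frac1{n_i}\sum_{s=t}^{i-1}g(X_s)$. By exchangeability, $\E[\one_G(X)g(X_s)]=qQ_t$ for every $s\ge t$. So \eqref{form} gives
\[
\langle g,a_i\rangle_i=\Big(1+\frac{i-t}{n_i}\Big)Q_t=\frac{n_t}{n_i}Q_t.
\]
Next, we have $\Var_{V_i}g\le\frac{n_t}{n_i}\Var_{V_t}g$, and $M$ is a martingale. As $a_t=h_t+d_t$ with $d_t$ nondecreasing, it follows that
\[
\langle g,g\rangle_i\le\frac{n_t}{n_i}\langle g,g\rangle_t\le\frac{n_t}{n_i}Q_t.
\]
Likewise $\langle h_i,h_i\rangle_i\le P_i$. Writing $a_i=h_i+d_i$ and applying the Cauchy--Schwarz inequality, we obtain
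\[
Q_t=\frac{n_i}{n_t}\langle g,h_i\rangle_i+R_{ti}\le\sqrt{Q_tP_i}+R_{ti}.
\]
With $x=\sqrt{Q_t}$ and $y=\sqrt{P_i}$, this yields
\[
Q_t-P_i-2cR_{ti}\le x^2-y^2-2c(x^2-xy)=(1-c)^2x^2-(y-cx)^2,
\]
which proves the claim. \qed

\medskip

We now combine the three claims, taking $c=(1-2p)^2$. By Claim~\ref{c3},
\begin{equation}\label{early}
\sum_{t=1}^k\Big(\frac{k+1}2-t\Big)P_t=\frac12\sum_{t<i}(P_t-P_i)\le\frac k2\sum_t(P_t-Q_t)+cR+\frac k2(1-c)^2P.
\end{equation}
As a function of a real variable $t\in[1,k]$, the number $\ell_t$ is concave and decreasing. At $t=(k+1)/2$ its value is $\bar\ell$, and its slope has absolute value
\[
\frac{\rho(n-2k)}{\big(n-(3k-1)/2\big)^2}\le\frac\rho{n-k}=\frac{\rho^2}k.
\]
We bound $\ell_t$ by its tangent at this point. The right side of \eqref{early} is nonnegative, so
\[
\sum_t\ell_tP_t\le\bar\ell P+\frac{\rho^2}2\sum_t(P_t-Q_t)+\frac{c\rho^2}kR+\frac{\rho^2}2(1-c)^2P.
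\]
Here $\rho^2(1-c)^2/2=8p^4$. By Claim~\ref{c2},
\[
\frac{c\rho^2}kR\le\Big(\frac{(n-2k)(n+k)}{n(n-k)}\Big)^2\sigma=(1-2p\rho)^2\sigma.
\]
Using Claim~\ref{c1} and $P=N+\sigma$, we arrive at
\begin{align*}
\sum_t(1-\ell_t)P_t\ \ge\ &(1-\bar\ell-8p^4)N-\frac{\rho^2}2(m-2)e^{N-m+2}\\
&+\Big(4p\rho(1-p\rho)-\bar\ell-8p^4-\frac{\rho^2}2\Big)\sigma.
\end{align*}
Since $m\ge6$ and $\theta\ge2/3$, we have $\bar\ell\le\frac56\rho^2$ and $8p^4\le\frac29\rho^2$, while
\[
4p\rho(1-p\rho)=4\rho^2(1-p)(1-p\rho)\ge3\rho^2.
\]
So the coefficient of $\sigma$ is positive. By Lemma~\ref{averages}, this finishes the proof of Lemma~\ref{mass}.
\end{proof}

\section{A deletion lemma}

We first fix the numbers that control the density during the removal process. Let
\[
(b_3,\dots,b_8)=(0.594,\ 0.3783,\ 0.269,\ 0.21,\ 0.1729,\ 0.1472),
\]
and let $b_m=1/(m-1.2)$ for $m\ge9$. Note that $b_m\ge1/(m-1)$ for all $m\ge3$. Let $\lambda_4=1/9$, $\lambda_5=1/16$, and
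\[
\lambda_m=\frac1{(m-1)(2m-3)}+\frac8{m^4}+\frac{1.4\,(m-2)e^{2-m}}{(m-1)^2}\qquad\text{for }m\ge6.
\]

\begin{lem}\label{numbers}
For every $m\ge4$, we have $(1-b_m)(1-\lambda_m)\ge e^{-b_{m-1}}$.
\end{lem}

\begin{proof}
The cases $m\le9$ are listed in the following table.
\[
\begin{array}{c|cccccc}
m&4&5&6&7&8&9\\\hline
\lambda_m\le&1/9&1/16&0.0325&0.0198&0.0134&0.0097\\
(1-b_m)(1-\lambda_m)\ge&0.55262&0.68531&0.76432&0.81072&0.84137&0.86333\\
e^{-b_{m-1}}\le&0.55212&0.68503&0.76415&0.81059&0.84123&0.86313
\end{array}
\]

Let $m\ge10$ and $y=b_m\le1/8.8$. Then $b_{m-1}=y/(1-y)$, so
\[
b_{m-1}+\log(1-b_m)=\sum_{i\ge2}\Big(1-\frac1i\Big)y^i\ge\frac{y^2}2+\frac{2y^3}3.
\]
The first term of $\lambda_m$ is
\[
\frac{y^2}{2(1+0.2y)(1-0.3y)}\le\frac{y^2}2+0.055y^3.
\]
The other two terms, divided by $y^3$, are decreasing for $m\ge10$. At $m=10$ these ratios are less than $0.546$ and $0.032$. Thus $\lambda_m\le y^2/2+0.633y^3\le0.572y^2$, and
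\[
-\log(1-\lambda_m)\le\lambda_m+\frac{\lambda_m^2}{2(1-\lambda_m)}\le\frac{y^2}2+0.653y^3.
\]
The lemma follows.
\end{proof}

\begin{lem}\label{deletion}
Let $k\ge2$, $m\ge4$ and $\theta=k/(k+1)$. Let $F$ be a stable $k$-graph on $(k+1)m-1$ vertices with $q(F)\le\theta^ke^{\theta b_m}$. Then some $(k+1)$-set $T$ contains an edge of $F$ and satisfies
\[
q(F-T)\le\theta^ke^{\theta b_{m-1}}.
\]
\end{lem}

\begin{proof}
We use the notation of Sections 3--5. If $q=0$, any $T$ works. Also $q\le e^{-\theta(1-b_m)}<1$. So we may assume $0<q<1$.

Suppose that $\E w(T)\ge q(1-\lambda)N$ for some $\lambda<1$. By Lemmas~\ref{positive} and~\ref{averages}, there is a set $T$ with $w(T)>0$, which therefore contains an edge of $F$, such that
\begin{equation}\label{step}
q(F-T)\le\frac{q}{(1-\lambda)N}\Big(\frac{N+k}{k+1}\Big)^{k+1}=\frac{\theta^k}{(1-\lambda)z},
\end{equation}
where $z=(k+1)(1-q^{1/k})$. Below we use that $1-\theta x\ge(1-x)^\theta$ for $0\le x<1$.

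First suppose that $q<\theta^k$, so that $z>1$. By Lemma~\ref{mass} we may take $\lambda=\rho^2\le\theta/(m-1)^2$. Since $-\log(1-(m-1)^{-2})\le1/(m-1)\le b_{m-1}$, the required bound follows from \eqref{step}.

Now write $q=\theta^ke^{\theta b}$ with $0\le b\le b_m$. Then
\[
N=(k+1)e^{-b/(k+1)}-k\in[1-b,1]\qquad\text{and}\qquad z=k+1-ke^{b/(k+1)}.
\]
We have $z\ge(1-b)^\theta$. Indeed, both sides equal $1$ at $b=0$, and their derivatives in $b$ satisfy $-\theta e^{b/(k+1)}\ge-\theta(1-b)^{-1/(k+1)}$.

We claim that we may take $\lambda=\theta\lambda_m$. For $m\in\{4,5\}$, this follows from the first bound in Lemma~\ref{mass}. For $m\ge6$, we use the second bound together with
\[
\bar\ell\le\frac{\theta}{(m-1)(2m-3)},\qquad p^4\le\frac\theta{m^4},\qquad\rho^2\le\frac\theta{(m-1)^2},\qquad\frac{e^N}N\le2.8.
\]
The second of these holds since $k(k+1)m^2\le n^2$, and the last holds since $0.79\le N\le1$.

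By \eqref{step} and Lemma~\ref{numbers}, we conclude that
\[
q(F-T)\le\theta^k\big((1-b_m)(1-\lambda_m)\big)^{-\theta}\le\theta^ke^{\theta b_{m-1}}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}}

The theorem is trivial for $m\le2$, so let $m\ge3$. By Lemma~\ref{shift}, we may assume that $F$ is stable. By repeated use of Lemma~\ref{restrict}, we may also assume that $n=(k+1)m-1$. Then $F$ has at most $\binom{km}{k}$ non-edges. With $\theta=k/(k+1)$, we obtain
\[
\frac{q(F)}{\theta^k}\le\prod_{i=0}^{k-1}\frac{(k+1)(km-i)}{k(n-i)}=\prod_{i=0}^{k-1}\Big(1+\frac{k-i}{k(n-i)}\Big)\le\exp\Big(\frac{k+1}{2(n-k)}\Big).
\]
The exponent equals $\frac1{2(m-1)}$, which is at most $\theta b_m$.

We now apply Lemma~\ref{deletion} with the parameters $m,m-1,\dots,4$ in turn, each time to the stable $k$-graph left by the previous step. This gives a matching of size $m-3$ in $F$, and a stable $k$-graph $F'\subseteq F$ on $3k+2$ vertices disjoint from that matching, with $q(F')\le\theta^ke^{0.594\,\theta}$.

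Put $\varepsilon=1/(k+1)=1-\theta\le1/3$. Since $-k\log\theta\ge\theta(1+\varepsilon/2)$, we have
\[
-\log q(F')\ge\theta\Big(0.406+\frac\varepsilon2\Big)>\log\frac32-\frac\varepsilon3\ge\log\Big(1+\frac\theta2\Big),
\]
where the last inequality holds by concavity of the logarithm. Hence
\[
q(F')<\frac1{1+\theta/2}=1-\frac k{3k+2}.
\]
By Theorem~\ref{ekr}, $F'$ has two disjoint edges. Therefore $\nu(F)\ge m-1$, and Theorem~\ref{main} is proved. \qed

\medskip

\noindent{\it Proof of Corollary~\ref{cor}.} For (i), let $m'=\min\{m,\lfloor\frac{n+1}{k+1}\rfloor\}$. Then $n\ge(k+1)m'-1$ and $|F|\ge|S(n,m',k)|$, so $\nu(F)\ge m'-1$ by Theorem~\ref{main}. If $k\ge m-2$, then $n+1\ge km+1\ge(k+1)(m-1)$, so $m'\ge m-1$.

For (ii), Theorem~\ref{main} with $m+1$ in place of $m$ gives
\[
|F|<\sum_{i=1}^m\binom{n-i}{k-1}\le\frac m{m-1}\sum_{i=1}^{m-1}\binom{n-i}{k-1}\le\frac m{m-1}f(n,m,k).
\]
This completes the proof. \qed

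\end{document}
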